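\documentclass[12pt,a4paper]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title{P\'olya's conjecture for convex domains\\ in the hyperbolic plane}
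\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Laptev's shifted P\'olya conjecture for all convex domains of finite area in the hyperbolic plane of curvature $-\kappa^2$. Their Dirichlet eigenvalues satisfy
\[
\lambda_k(\Omega)>\frac{\kappa^2}{4}+\frac{4\pi k}{\Vol_\kappa(\Omega)},\qquad k\ge1,
\]
and neither constant can be increased. The same inequality holds for every domain that is ruled by a one-parameter family of geodesic segments. No symmetry, boundedness or boundary regularity is assumed. The proof factors a differential operator on each segment into two explicit Volterra operators. This reduces the problem to a first order system whose total phase is exactly the conjectured Weyl term. As a consequence, the conjecture also holds in every higher dimension for a class of warped products over such domains.
\end{abstract}

\section{Introduction}

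Let $\Omega$ be a nonempty open set of finite volume in Euclidean or hyperbolic space of dimension $d\ge2$. We list the eigenvalues of its Dirichlet Laplacian, with multiplicity, as $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$, and we put
\[
N_\Omega(\lambda)=\#\{j\ge1:\lambda_j(\Omega)\le\lambda\},
\qquad C_d=\frac{\omega_d}{(2\pi)^d},
\]
where $\omega_d$ is the volume of the unit ball of $\R^d$. For $\Omega\subset\R^d$, Weyl's law gives $N_\Omega(\lambda)\sim C_d|\Omega|\lambda^{d/2}$ as $\lambda\to\infty$. P\'olya \cite{Polya54} conjectured that
\begin{equation}\label{eq:polya}
N_\Omega(\lambda)\le C_d|\Omega|\lambda^{d/2}\qquad\text{for all }\lambda>0.
\end{equation}

P\'olya \cite{Polya61} verified \eqref{eq:polya} for tiling domains. Berezin \cite{Berezin} and Li and Yau \cite{LiYau} showed that it holds for every domain after one integration in $\lambda$, and Laptev \cite{Laptev} showed that it passes to Cartesian products. Filonov, Levitin, Polterovich and Sher \cite{FLPS} proved it for balls. In a recent preprint, Tang and Wang \cite{TW} prove it for all bounded simply connected domains in $\R^2$. They transport the complex derivatives of a Helmholtz solution around the boundary and obtain a unitary operator whose total phase is the Weyl term. Baur \cite{Baur} has turned this into an exact counting formula.

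This paper concerns the hyperbolic space $\Hy^d_\kappa$ of curvature $-\kappa^2$, with volume $\Vol_\kappa$. There the spectrum of the Laplacian starts at $\rho_{d,\kappa}^2=(d-1)^2\kappa^2/4$ \cite{McKean}. In 2023 Laptev proposed that \eqref{eq:polya} remains true when energy is measured from this point; see \cite{ILW} and \cite[Conjecture~1]{DZ}.

\begin{conjecture}[Laptev]\label{conj}
For every nonempty open set $\Omega\subset\Hy^d_\kappa$ of finite volume and every $s>0$,
\begin{equation}\label{eq:laptev}
N_\Omega(\rho_{d,\kappa}^2+s^2)\le C_d\Vol_\kappa(\Omega)s^d .
\end{equation}
\end{conjecture}

Ilyin, Laptev and Weinmann \cite{ILW} obtained \eqref{eq:laptev} with a larger constant and tested the sharp version numerically on a planar example. Integrated versions are due to Strichartz \cite{Strichartz} and to Dai and Zhao \cite{DZ}. Dai and Zhao also proved \eqref{eq:laptev} itself for geodesic balls in all dimensions, and deduced it for planar sectors, disjoint unions of balls and sets that tile a ball. These are the only cases that we have found in the literature. All of them rest on separation of variables.

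Our first result settles the conjecture for all convex domains in dimension two.

\begin{theorem}\label{thm:convex}
Let $\Omega\subset\Hy^2_\kappa$ be a nonempty, open, geodesically convex set of finite area. Then
\begin{equation}\label{eq:main-count}
N_\Omega\left(\frac{\kappa^2}{4}+s^2\right)<\frac{\Vol_\kappa(\Omega)}{4\pi}s^2,\qquad s>0.
\end{equation}
Equivalently,
\begin{equation}\label{eq:main-eigen}
\lambda_k(\Omega)>\frac{\kappa^2}{4}+\frac{4\pi k}{\Vol_\kappa(\Omega)},\qquad k\ge1 .
\end{equation}
Neither $\kappa^2/4$ nor $4\pi$ can be increased in this class of domains.
\end{theorem}

The proof uses convexity only along one family of geodesics.

\begin{definition}\label{def:ruled}
A nonempty open set $\Omega\subset\Hy^2_\kappa$ is \emph{ruled} if it has global smooth coordinates $(x,y)$, ranging over an open set $D\subset\R^2$, with two properties. First, each section $D_x=\{y:(x,y)\in D\}$ is an interval, possibly empty. Second, the metric has the form
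\begin{equation}\label{eq:metric}
\mathrm dy^2+\nu(x,y)^2\,\mathrm dx^2,\qquad \nu>0 .
\end{equation}
\end{definition}

The curves $x=\mathrm{const}$ are then geodesic segments parametrized by arclength. Every convex domain is ruled. So is every open subset of the upper half-plane that lies between two graphs, however irregular they are.

\begin{theorem}\label{thm:ruled}
Inequalities \eqref{eq:main-count} and \eqref{eq:main-eigen} hold for every ruled open set $\Omega\subset\Hy^2_\kappa$ of finite area.
\end{theorem}

Proposition~\ref{prop:count} gives this bound with a positive remainder. Corollaries~\ref{cor:pencils} and~\ref{cor:unions} list further examples and treat disjoint unions.

Let us describe the proof, taking $\kappa=1$. The geodesic segments change with $x$ in an arbitrary way, so an expansion in their own eigenfunctions would produce coupling terms that we could not control. We use instead one convolution operator $B$ on the whole line, the same for all segments. Its kernel $b$ is positive definite and satisfies $b(0)=s^2/4$. The main step is the inequality
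\begin{equation}\label{eq:intro-key}
\int_I\left(|u'|^2-\left(\tfrac14+s^2\right)|u|^2\right)\nu\dd y\ \ge\ -\int_I|Bu|^2\,\nu\dd y ,
\end{equation}
valid when $u$ is supported in an interval $I$ on which $\nu>0$ and $\nu''=\nu$. It is essential that the right side is an integral over $I$ only, although $Bu$ is not supported in $I$. This comes from a factorization into Volterra operators. A term of order zero in the two factors absorbs the constant $1/4$, and this is how the spectral shift enters. Inequality \eqref{eq:intro-key} turns the Dirichlet problem into a first order system in $x$. The trace of its coefficient is $b(0)$ times the rate at which area is swept out, and averaging over boundary conditions converts this trace into an eigenvalue count.

The idea of bounding a Dirichlet count by the total phase of a monotone unitary family, with the phase given by an area, is that of Tang and Wang \cite{TW}. Their family is a transport along the boundary of a Euclidean domain. Ours evolves across the interior and needs no information about the boundary. The counting lemma that we use is a form of the classical matrix Pr\"ufer method \cite{Atkinson}. The new ingredients are the kernel $b$ and the inequality \eqref{eq:intro-key}.

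Our last result carries the planar theorem to higher dimensions. It is a hyperbolic version of Laptev's product theorem \cite{Laptev}, and its proof is much simpler than that of Theorem~\ref{thm:ruled}. Take $\kappa=1$, write $\Hy^d=\Hy^d_1$ and $\Hy^1=\R$, and let $d=n+m$. Then $\Hy^d$ is isometric to $X\times\Hy^m$ with the metric
\begin{equation}\label{eq:warped}
\nu(z)^2g_X+g_{\Hy^m},\qquad z\in\Hy^m,
\end{equation}
in each of the following two cases:
\begin{itemize}
\item[(a)] $X=\Hy^n$, and $\nu(z)$ is the hyperbolic cosine of the distance from $z$ to a fixed point;
\item[(b)] $X=\R^n$, and $1/\nu(z)$ is the height of $z$ in the upper half-space model.
\end{itemize}

\begin{theorem}\label{thm:products}
Let $n\ge2$ and $m\in\{1,2,3\}$. Let $\omega\subset X$ be a nonempty open set of finite volume that satisfies \eqref{eq:laptev} in case \textup{(a)}, or \eqref{eq:polya} in case \textup{(b)}. Let $U\subset\Hy^m$ be any nonempty open set for which $\omega\times U\subset\Hy^{n+m}$ has finite volume. Then $\omega\times U$ satisfies \eqref{eq:laptev}.
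\end{theorem}

Starting from any ruled planar set of finite area and applying case (a) repeatedly, we obtain domains that satisfy Conjecture~\ref{conj} in every dimension. We do not prove the conjecture in full. In the plane our argument does not cover domains with holes, or simply connected domains that branch so much that they are not ruled. For $d\ge3$ it does not cover general convex domains.

Section~\ref{sec:prelim} contains the geometric preliminaries, the counting lemma and the construction of the kernel. Theorems~\ref{thm:convex} and~\ref{thm:ruled} and their corollaries are proved in Section~\ref{sec:ruled}, and Theorem~\ref{thm:products} in Section~\ref{sec:products}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Geometric and spectral preliminaries}

Multiplying the metric of $\Hy^2_\kappa$ by $\kappa^2$ gives $\Hy^2$. This divides eigenvalues by $\kappa^2$, multiplies areas by $\kappa^2$, and preserves the classes of convex and of ruled sets. From now on we therefore take $\kappa=1$ and omit it from the notation. Inner products are linear in the first argument.

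We use the min--max principle in the form
\begin{equation}\label{eq:minmax}
\lambda_k(\Omega)=\inf_{\substack{E\subset C_c^\infty(\Omega)\\ \dim E=k}}\ \max_{0\ne u\in E}
\frac{\int_\Omega|\nabla u|^2}{\int_\Omega|u|^2}.
\end{equation}
Our lower bounds apply directly to these numbers and show that they tend to infinity. Discreteness of the spectrum thus needs no separate argument.

The metric \eqref{eq:metric} has area element $\nu\dd x\dd y$ and Gaussian curvature $-\partial_y^2\nu/\nu$. Hence, for a ruled set,
\begin{equation}\label{eq:jacobi}
\partial_y^2\nu=\nu\qquad\text{in }D.
\end{equation}
For $u\in C_c^\infty(D)$ we have
\begin{equation}\label{eq:form}
\int_\Omega\left(|\nabla u|^2-\lambda|u|^2\right)
=\iint_D\left(\frac{|\partial_xu|^2}{\nu}+\left(|\partial_yu|^2-\lambda|u|^2\right)\nu\right)\dd x\dd y .
\end{equation}

If $P$ is a nonnegative matrix or compact operator, $\delta_j(P)$ denotes its $j$th largest eigenvalue, counted with multiplicity. Recall that $|\delta_j(P)-\delta_j(P')|\le\|P-P'\|$.

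\subsection{First order systems and phase counting}

\begin{lemma}\label{lem:phase}
Let $M$ be a bounded measurable function on $[x_0,x_1]$ with values in the Hermitian $q\times q$ matrices, and suppose that $M(x)\ge\varepsilon>0$. Put
\[
P=\int_{x_0}^{x_1}M(x)\dd x,\qquad T=\Tr P .
\]
Let $W\subset H_0^1((x_0,x_1);\mathbb C^q)$ be a subspace of dimension $k<q$ such that
\[
\int_{x_0}^{x_1}\langle M^{-1}w',w'\rangle\dd x<\int_{x_0}^{x_1}\langle Mw,w\rangle\dd x,
\qquad 0\ne w\in W .
\]
Then
\begin{equation}\label{eq:phase}
\pi k\le T-\frac{\delta_{k+1}(P)}{1+T}.
\end{equation}
\end{lemma}

\begin{proof}
Give $L^2((x_0,x_1);\mathbb C^q)$ the equivalent norm $\|w\|_M^2=\int\langle Mw,w\rangle\dd x$. For $\alpha\in(-\pi,\pi]$ define
\[
S_\alpha w=-\ii M^{-1}w',\qquad w\in H^1,\quad w(x_1)=e^{\ii\alpha}w(x_0).
\]
The operator $-\ii\,\mathrm d/\mathrm dx$ is self-adjoint on this domain for the usual norm. Hence $S_\alpha$ is self-adjoint for $\|\cdot\|_M$, and it has compact resolvent. Let $n(\alpha)$ be the number of its eigenvalues in $(-1,1)$, with multiplicity. By the spectral theorem, $n(\alpha)$ is at least the dimension of any subspace of the domain whose nonzero elements satisfy $\|S_\alpha w\|_M<\|w\|_M$. The space $W$ has this property for every $\alpha$, so
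\begin{equation}\label{eq:n-lower}
n(\alpha)\ge k .
\end{equation}

We next compute the integral of $n$. For $t\in\mathbb C$ let $Z_t$ solve $Z_t'=\ii tMZ_t$ with $Z_t(x_0)=I$, and put $U(t)=Z_t(x_1)$. The matrix $U(t)$ is entire in $t$, and $\det U(t)=e^{\ii tT}$. For real $t$ the matrices $Z_t(x)$ are unitary and $(Z_t^*\partial_tZ_t)'=\ii Z_t^*MZ_t$. Therefore
\begin{equation}\label{eq:monotone}
-\ii\,U(t)^*U'(t)=\int_{x_0}^{x_1}Z_t^*MZ_t\dd x>0 .
\end{equation}
The eigenvalues and eigenprojections of an analytic family of matrices that is normal for real $t$ are analytic on the real axis \cite[Chapter~II, Theorem~1.10]{Kato}. Write the eigenvalues of $U(t)$ as $e^{\ii\alpha_j(t)}$, $1\le j\le q$, with $\alpha_j$ real analytic and $\alpha_j(0)=0$. By first order perturbation theory and \eqref{eq:monotone}, $\alpha_j'>0$. The determinant gives $\sum_j\alpha_j(t)=tT$.

The multiplicity of $t$ as an eigenvalue of $S_\alpha$ is $\dim\ker(U(t)-e^{\ii\alpha})$. Consequently
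\[
n(\alpha)=\sum_{j=1}^q\#\Bigl(\bigl(\alpha_j(-1),\alpha_j(1)\bigr)\cap(\alpha+2\pi\mathbb Z)\Bigr),
\]
and so
\begin{equation}\label{eq:n-average}
\int_{-\pi}^{\pi}n(\alpha)\dd\alpha=\sum_{j=1}^q\bigl(\alpha_j(1)-\alpha_j(-1)\bigr)=2T .
\end{equation}
Together with \eqref{eq:n-lower}, this already gives $\pi k\le T$.

For the remainder, let $\delta=\delta_{k+1}(P)$ and $|\alpha|<\delta/(1+T)$; note that $\delta/(1+T)<1$. Take $k+1$ orthonormal eigenvectors of $P$ with eigenvalues at least $\delta$. For $c\ne0$ in their span, set
\[
g=(e^{\ii\alpha}-1)P^{-1}c,\qquad w(x)=c+\int_{x_0}^xM(\xi)g\dd\xi .
\]
Then $w(x_0)=c$, $w(x_1)=e^{\ii\alpha}c$ and $S_\alpha w=-\ii g$. Regarding $c$ and $g$ as constant functions, we have
\[
\|g\|_M^2=|e^{\ii\alpha}-1|^2\langle P^{-1}c,c\rangle\le\frac{\alpha^2}{\delta^2}\|c\|_M^2 .
\]
Since $0\le\int_{x_0}^xM\le P\le T$, we also have $|w(x)-c|^2\le T\|g\|_M^2$, and hence $\|w-c\|_M\le T\|g\|_M$. It follows that
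\[
\|w\|_M-\|S_\alpha w\|_M\ge\|c\|_M-(1+T)\|g\|_M>0 .
\]
Thus $n(\alpha)\ge k+1$ on an interval of length $2\delta/(1+T)$. Inserting this and \eqref{eq:n-lower} into \eqref{eq:n-average} proves \eqref{eq:phase}.
\end{proof}

\subsection{A positive definite kernel}\label{subsec:kernel}

Fix $s>0$. For $\re\sigma>-1/2$ define
\begin{equation}\label{eq:theta}
\theta(\sigma)=\int_0^\infty e^{-\sigma r}\,\frac{\sin sr}{2r\cosh(r/2)}\dd r .
\end{equation}
For $\re\sigma\ge0$ and $p,r\in\R$ we set
\begin{equation}\label{eq:G}
G(\sigma)=s\tan\theta(\sigma),\qquad
\beta(p)=\re G(\ii p),\qquad
b(r)=\frac1{2\pi}\int_\R\beta(p)e^{\ii pr}\dd p .
\end{equation}

\begin{lemma}\label{lem:kernel}
These functions are well defined and have the following properties.
\begin{itemize}
\item[\textup{(i)}] The function $\beta$ is even and strictly positive. It is continuous in $(p,s)$, and $\beta(p)=O(e^{-\pi|p|})$ locally uniformly in $s$. In particular, $b$ is real, even, smooth and bounded.
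\item[\textup{(ii)}] We have $b(0)=s^2/4$, and $2\int_0^\infty e^{-\sigma r}b(r)\dd r=G(\sigma)$ for $\sigma>0$.
\item[\textup{(iii)}] For $\sigma>0$,
\begin{equation}\label{eq:functional}
\left(\sigma+\tfrac12+G(\sigma)\right)\left(\sigma+\tfrac12+G(\sigma+1)\right)=\left(\sigma+\tfrac12\right)^2+s^2 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have
\[
\frac{\sin sr}{r}=\frac12\int_{-s}^se^{\ii tr}\dd t,
\qquad
\int_\R\frac{e^{\ii tr}}{\cosh(r/2)}\dd r=\frac{2\pi}{\cosh\pi t}.
\]
Therefore
\begin{equation}\label{eq:retheta}
\re\theta(\ii p)=\frac\pi4\int_{-s}^s\frac{\mathrm dt}{\cosh\pi(p-t)}\in\left(0,\frac\pi4\right),
\end{equation}
because $1/\cosh\pi t$ has integral one over $\R$. Two integrations by parts in \eqref{eq:theta} give
\begin{equation}\label{eq:theta-asym}
\theta(\sigma)=\frac{s}{2\sigma}+O(|\sigma|^{-2}),\qquad|\sigma|\to\infty,\quad\re\sigma\ge0 .
\end{equation}
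By the maximum principle, $0<\re\theta<\pi/4$ in the closed right half-plane. Hence $G$ is holomorphic and bounded there. For $0<\xi<\pi/4$ and $\eta\in\R$,
\[
0<\re\tan(\xi+\ii\eta)=\frac{\sin2\xi}{\cos2\xi+\cosh2\eta}\le2\xi .
\]
Thus $0<\beta(p)\le2s\re\theta(\ii p)$, and the decay follows from \eqref{eq:retheta}. Continuity is clear from \eqref{eq:theta}, and $\beta$ is even because $G(\bar\sigma)=\overline{G(\sigma)}$.

(ii) The bounded harmonic function $\re G$ is the Poisson integral of $\beta$. So the two sides of
\begin{equation}\label{eq:schwarz}
G(\sigma)=\frac1\pi\int_\R\frac{\beta(p)}{\sigma-\ii p}\dd p,\qquad\re\sigma>0,
\end{equation}
are holomorphic functions with the same real part. Both tend to zero as $\sigma\to+\infty$, so they are equal. By Fubini's theorem the right side is twice the Laplace transform of $b$. Multiply \eqref{eq:schwarz} by $\sigma$ and let $\sigma\to+\infty$. By \eqref{eq:theta-asym} we obtain $s^2/2=2b(0)$.

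(iii) Put $\tau=\sigma+1/2$. Since $1+e^{-r}=2e^{-r/2}\cosh(r/2)$,
\[
\theta(\sigma)+\theta(\sigma+1)=\int_0^\infty e^{-\tau r}\frac{\sin sr}{r}\dd r=\arctan\frac s\tau .
\]
The addition formula for the tangent gives
\[
\tau\bigl(G(\sigma)+G(\sigma+1)\bigr)=s^2-G(\sigma)G(\sigma+1),
\]
which is \eqref{eq:functional}.
\end{proof}

\section{P\'olya's inequality for ruled sets}\label{sec:ruled}

Throughout this section $s>0$, $\lambda=1/4+s^2$, and $b$ is the kernel \eqref{eq:G}.

\subsection{An inequality on a geodesic segment}

For a continuous function $u$ on $\R$ we write, whenever the integrals converge,
\[
B_+u(y)=\int_{-\infty}^yb(y-t)u(t)\dd t,\qquad
B_-u(y)=\int_y^{\infty}b(y-t)u(t)\dd t .
\]
Since $b$ is real and even, $B_-$ is the formal adjoint of $B_+$. Their sum $B=B_++B_-$ is convolution with $b$.

\begin{proposition}\label{prop:segment}
Let $I$ be a compact interval, and let $\nu$ be a solution of $\nu''=\nu$ that is positive on $I$. Then every $u\in C_c^\infty(\R)$ with support in $I$ satisfies
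\begin{equation}\label{eq:segment}
\int_I\left(|u'|^2-\lambda|u|^2+|Bu|^2\right)\nu\dd y\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
The kernel is real, so we may assume that $u$ is real.

\emph{Step 1: factorization.} Put
\[
f=u'+\tfrac12u+2B_+u,\qquad g=e^yf,\qquad h=g'-\tfrac12g+2B_+g .
\]
These functions are smooth and vanish to the left of $I$. The functions $f$ and $f'$ are bounded, so $g$, $g'$ and $h$ are $O(e^y)$. Write $\mathcal Lf(\sigma)=\int_\R e^{-\sigma y}f(y)\dd y$. For $\sigma>0$, Lemma~\ref{lem:kernel}(ii) gives
\begin{align*}
\mathcal Lg(\sigma+1)=\mathcal Lf(\sigma)&=\left(\sigma+\tfrac12+G(\sigma)\right)\mathcal Lu(\sigma),\\
\mathcal Lh(\sigma+1)&=\left(\sigma+\tfrac12+G(\sigma+1)\right)\mathcal Lg(\sigma+1).
\end{align*}
By \eqref{eq:functional}, $\mathcal Lh(\sigma+1)=(\sigma^2+\sigma+\lambda)\mathcal Lu(\sigma)$. Uniqueness of the Laplace transform yields
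\begin{equation}\label{eq:factor}
h=e^y(u''+u'+\lambda u)=(e^yu')'+\lambda e^yu .
\end{equation}

\emph{Step 2: the weights $e^{\pm y}$.} Multiply \eqref{eq:factor} by $u$ and integrate. Integration by parts and Fubini's theorem give
\begin{equation}\label{eq:paired}
\int_\R\left(\lambda u^2-u'^2\right)e^y\dd y
=\int_\R\left(u'+\tfrac12u+2B_+u\right)\left(-u'-\tfrac12u+2B_-u\right)e^y\dd y .
\end{equation}
On the right, the first factor vanishes to the left of $I$ and the second vanishes to the right of $I$. Both integrals may therefore be taken over $I$. This is the point at which we use that $I$ is an interval.

Let $Au=u'+B_+u-B_-u$. The two factors in \eqref{eq:paired} are $Bu\pm(Au+u/2)$. This proves the identity
\begin{equation}\label{eq:squares}
\int_I\left(u'^2-\lambda u^2+(Bu)^2\right)e^{\pm y}\dd y=\int_I\left(Au\pm\tfrac12u\right)^2e^{\pm y}\dd y
\end{equation}
with the upper signs. The reflection $y\mapsto-y$ commutes with $B$ and anticommutes with $A$, so the identity holds with the lower signs as well.

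\emph{Step 3: a general weight.} Write $\nu=c_+e^y+c_-e^{-y}$. The operator $A$ is formally skew-adjoint, so $\int_Iu\,Au\dd y=0$. Taking a linear combination of the two identities \eqref{eq:squares}, we find that for every constant $a\in\R$ the left side of \eqref{eq:segment} equals
\[
\int_I\left(\nu\,(Au)^2+(\nu'-a)\,u\,Au+\tfrac14\nu\,u^2\right)\dd y .
\]
The integrand is nonnegative if $|\nu'-a|\le\nu$ on $I$, that is, if
\begin{equation}\label{eq:choice}
-2c_-e^{-y}\le a\le2c_+e^y,\qquad y\in I .
\end{equation}
If $c_+\ge0$ and $c_-\ge0$, take $a=0$. Otherwise $c_+c_-<0$, because $\nu>0$ on $I$. The two bounds in \eqref{eq:choice} then have the same sign, their product is the constant $-4c_+c_-$, and the upper one exceeds the lower one by $2\nu>0$. Their signed geometric mean $a=2\operatorname{sgn}(c_+)\sqrt{-c_+c_-}$ therefore satisfies \eqref{eq:choice}.
\end{proof}

\begin{remark}
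Suppose that the coefficient $1/2$ in $f$ and $h$ is replaced by $c$. Comparing terms as $\sigma\to\infty$ shows that a smooth kernel for which \eqref{eq:factor} holds must satisfy $4b(0)=\lambda-c(1-c)$. The choice $c=0$ would lead at best to the bound $\lambda\Vol(\Omega)/4\pi$, with no shift. The optimal choice $c=1/2$ removes exactly the bottom of the spectrum.
\end{remark}

\subsection{From segments to eigenvalue counting}

Let $\Omega$ be a ruled set of finite area $V$, with coordinate domain $D$. For $y\in\R$ define $\varphi_y\in L^2(\R)$ by
\[
\varphi_y(p)=\sqrt{\frac{\beta(p)}{2\pi}}\,e^{\ii py},
\qquad\text{so that}\qquad\langle\varphi_t,\varphi_y\rangle=b(y-t).
\]
For a measurable set $F\subset D$ let
\[
P_F=\iint_F\langle\,\cdot\,,\varphi_y\rangle\,\varphi_y\ \nu(x,y)\dd x\dd y .
\]
This is a nonnegative trace class operator on $L^2(\R)$. Since $\|\varphi_y\|^2=b(0)$,
\begin{equation}\label{eq:trace}
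\Tr P_F=\frac{s^2}{4}\iint_F\nu\dd x\dd y,
\qquad\text{and in particular}\qquad \Tr P_D=\frac{s^2V}{4}.
\end{equation}

The operator $P_D$ is injective. Indeed, if $P_Df=0$, then $\langle f,\varphi_y\rangle=0$ for all $y$ in some interval. This function of $y$ is real analytic because $\beta$ decays exponentially, so it vanishes identically. Hence $f\sqrt\beta=0$, and $f=0$. Therefore
\begin{equation}\label{eq:delta-positive}
\delta_j(P_D)>0\qquad\text{for all }j\ge1 .
\end{equation}
By Lemma~\ref{lem:kernel}(i), the vector $\varphi_y$ depends continuously on $s$, uniformly in $y$. So $P_D$ is norm continuous in $s$.

\begin{proposition}\label{prop:count}
If $\lambda_k(\Omega)\le1/4+s^2$, then
\begin{equation}\label{eq:remainder}
k\le\frac{s^2V}{4\pi}-\frac{\delta_{k+1}(P_D)}{\pi\left(1+s^2V/4\right)} .
\end{equation}
\end{proposition}

\begin{proof}
The right side is continuous in $s$, so we may assume that $\lambda_k(\Omega)<\lambda$. By \eqref{eq:minmax}, there is a space $E\subset C_c^\infty(D)$ of dimension $k$ on which the form \eqref{eq:form} is negative definite. Let $F_0\subset D$ be any compact set that contains the supports of all elements of $E$, and put
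\[
F=\left\{\bigl(x,(1-t)y+ty'\bigr):(x,y),(x,y')\in F_0,\ 0\le t\le1\right\}.
\]
This set is compact, and its sections $F_x$ are compact intervals or empty. It lies in $D$ because each $D_x$ is an interval. Choose $x_0<x_1$ with $F\subset(x_0,x_1)\times\R$.

By \eqref{eq:jacobi}, Proposition~\ref{prop:segment} applies on each section $F_x$. Combining it with \eqref{eq:form}, we get
\begin{equation}\label{eq:reduced}
\iint_F\frac{|\partial_xu|^2}{\nu}\dd x\dd y<\iint_F|Bu|^2\,\nu\dd x\dd y,\qquad0\ne u\in E,
\end{equation}
where $B$ acts in the variable $y$. To each $u\in E$ we associate the $L^2(\R)$-valued function
\[
v(x)=\int_\R u(x,y)\varphi_y\dd y .
\]
It is smooth, it has compact support in $(x_0,x_1)$, and $Bu(x,y)=\langle v(x),\varphi_y\rangle$.

Let $\Pi_q$ be orthogonal projections of rank $q$ in $L^2(\R)$ that converge strongly to the identity, and put $w=\Pi_qv$. By dominated convergence,
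\[
\iint_F|\langle w(x),\varphi_y\rangle|^2\,\nu\dd x\dd y\longrightarrow\iint_F|Bu|^2\,\nu\dd x\dd y\qquad\text{as }q\to\infty .
\]
These are Hermitian forms on the finite-dimensional space $E$, so the convergence is uniform on its unit sphere. For all large $q>k$ we therefore have
\begin{equation}\label{eq:reduced-q}
\iint_F\frac{|\partial_xu|^2}{\nu}\dd x\dd y<\iint_F|\langle w(x),\varphi_y\rangle|^2\,\nu\dd x\dd y,\qquad0\ne u\in E .
\end{equation}
In particular, the linear map $u\mapsto w$ is injective on $E$.

Fix such a $q$, and let $\varepsilon>0$. On the range of $\Pi_q$ define
\[
M(x)=\varepsilon+\int_{F_x}\langle\,\cdot\,,\Pi_q\varphi_y\rangle\,\Pi_q\varphi_y\ \nu(x,y)\dd y,\qquad x_0\le x\le x_1 .
\]
This function is bounded and measurable. The right side of \eqref{eq:reduced-q} is at most $\int\langle Mw,w\rangle\dd x$. To bound the left side from below, fix $x$ and let $\zeta=M(x)^{-1}w'(x)$. The Cauchy--Schwarz inequality gives
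\[
\langle M\zeta,\zeta\rangle=\langle w',\zeta\rangle=\int_{F_x}\partial_xu\,\langle\Pi_q\varphi_y,\zeta\rangle\dd y
\le\left(\int_{F_x}\frac{|\partial_xu|^2}{\nu}\dd y\right)^{1/2}\langle M\zeta,\zeta\rangle^{1/2}.
\]
Hence
\[
\langle M^{-1}w',w'\rangle=\langle M\zeta,\zeta\rangle\le\int_{F_x}\frac{|\partial_xu|^2}{\nu}\dd y .
\]
The functions $w$ thus form a $k$-dimensional space that satisfies the hypothesis of Lemma~\ref{lem:phase}. We conclude that
\begin{equation}\label{eq:before-limit}
\pi k\le\Tr P-\frac{\delta_{k+1}(P)}{1+\Tr P},\qquad P=\varepsilon(x_1-x_0)\Pi_q+\Pi_qP_F\Pi_q .
\end{equation}

Let $\varepsilon\to0$ and then $q\to\infty$. Since $\Pi_qP_F\Pi_q\to P_F$ in trace norm, the inequality in \eqref{eq:before-limit} holds with $P=P_F$. Finally, let $F_0$ run through a compact exhaustion of $D$. By \eqref{eq:trace}, $P_F\to P_D$ in trace norm, and \eqref{eq:remainder} follows.
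\end{proof}

\subsection{Proofs of Theorems~\ref{thm:convex} and~\ref{thm:ruled} and their corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
Let $k=N_\Omega(1/4+s^2)$, which is finite by Proposition~\ref{prop:count}. If $k=0$, then \eqref{eq:main-count} is trivial. Otherwise it follows from \eqref{eq:remainder} and \eqref{eq:delta-positive}. Given $k\ge1$, apply \eqref{eq:main-count} with $s^2=4\pi k/V$. Then fewer than $k$ eigenvalues are at most $1/4+s^2$, which is \eqref{eq:main-eigen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Write the points of the upper half-plane as $x+\ii e^{-y}$ with $(x,y)\in\R^2$. The hyperbolic metric becomes $\mathrm dy^2+e^{2y}\mathrm dx^2$. Each line $x=\mathrm{const}$ is a complete geodesic, so it meets a convex set in an interval. Thus $\Omega$ is ruled, and Theorem~\ref{thm:ruled} applies.

Geodesic disks $B_R$ show that the constants are optimal, as in \cite{DZ}. By Weyl's law $\lambda_k(B_R)\Vol(B_R)/k\to4\pi$ as $k\to\infty$. Also $\lambda_1(B_R)\to1/4$ as $R\to\infty$, since the disks exhaust $\Hy^2$.
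\end{proof}

Each of the three kinds of pencil of geodesics gives a class of nonconvex examples.

\begin{corollary}\label{cor:pencils}
Let $\Omega\subset\Hy^2_\kappa$ be a nonempty open set of finite area. Then \eqref{eq:main-count} and \eqref{eq:main-eigen} hold in each of the following cases, where the empty set counts as connected.
\begin{itemize}
\item[\textup{(i)}] Every geodesic ending at some fixed ideal point meets $\Omega$ in a connected set.
\item[\textup{(ii)}] Every geodesic orthogonal to some fixed geodesic meets $\Omega$ in a connected set.
\item[\textup{(iii)}] Every closed ray from some fixed point meets $\Omega$ in a connected set, and at least one of these rays misses $\Omega$.
\end{itemize}
\end{corollary}

\begin{proof}
Use horocyclic, Fermi and polar coordinates, respectively. For $\kappa=1$ the metric has the form \eqref{eq:metric} with $\nu=e^y$, $\cosh y$ and $\sinh y$. In the last case the angle $x\in(0,2\pi)$ is measured from a ray that misses $\Omega$.
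\end{proof}

Case (iii) includes the geodesic sectors treated in \cite{DZ}.

\begin{corollary}\label{cor:unions}
Let $\Omega\subset\Hy^2_\kappa$ have finite area and be the union of a nonempty, finite or countable family of disjoint ruled open sets. Then \eqref{eq:main-count} and \eqref{eq:main-eigen} hold. Moreover, for all $\gamma>0$ and $s>0$,
\[
\sum_{j\ge1}\left(\frac{\kappa^2}{4}+s^2-\lambda_j(\Omega)\right)_+^\gamma<\frac{\Vol_\kappa(\Omega)}{4\pi(\gamma+1)}\,s^{2\gamma+2}.
\]
\end{corollary}

\begin{proof}
Counting functions and areas are both additive over disjoint open sets, which gives the first assertion. The sum equals $\gamma\int_0^{s^2}(s^2-t)^{\gamma-1}N_\Omega(\kappa^2/4+t)\dd t$, and we insert \eqref{eq:main-count}.
\end{proof}

\section{Warped products in higher dimensions}\label{sec:products}

We need two known facts. The first is the Lieb--Thirring trace inequality \cite{LT,Araki}: for bounded nonnegative operators $R$ and $Y$ and for $r\ge1$,
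\begin{equation}\label{eq:ALT}
\Tr\,(YRY)^r\le\Tr\,(Y^rR^rY^r).
\end{equation}
The second is the Plancherel formula for $L=-\Delta_{\Hy^m}-\rho_m^2$, where $\rho_m=(m-1)/2$; see \cite{Strichartz,DZ}. If $f\ge0$ is bounded and compactly supported, and $Y$ is multiplication by a bounded, compactly supported, nonnegative function, then
\begin{equation}\label{eq:plancherel}
\Tr\,\bigl(Yf(L)Y\bigr)=\int_{\Hy^m}Y^2\ \cdot\int_0^\infty f(t^2)\,w_m(t)\dd t .
\end{equation}
Here $w_1(t)=1/\pi$, $w_2(t)=t\tanh(\pi t)/(2\pi)$ and $w_3(t)=t^2/(2\pi^2)$. In all three cases
\begin{equation}\label{eq:density}
w_m(t)\le mC_mt^{m-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
Let $\Omega=\omega\times U$. Put $\epsilon=1$ in case (a) and $\epsilon=0$ in case (b). Then $\Delta\nu=m\nu$ and $|\nabla\nu|^2=\nu^2-\epsilon$ on $\Hy^m$. It follows that
\begin{equation}\label{eq:potential}
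\frac{\Delta\nu^{n/2}}{\nu^{n/2}}=\frac{nm}{2}+\frac{n(n-2)}{4}\left(1-\frac{\epsilon}{\nu^2}\right)
\ge\rho_d^2-\rho_m^2-\frac{\epsilon\rho_n^2}{\nu^2}.
\end{equation}
Let $\psi_i$ be orthonormal Dirichlet eigenfunctions of $\omega$, and set $\tau_i^2=\lambda_i(\omega)-\epsilon\rho_n^2\ge0$. The hypothesis on $\omega$ says that
\begin{equation}\label{eq:base}
\#\{i:\tau_i^2\le t\}\le C_n\Vol(\omega)\,t^{n/2},\qquad t>0 .
\end{equation}

Suppose that $\lambda_k(\Omega)<\rho_d^2+s^2$. Choose a space $E\subset C_c^\infty(\Omega)$ of dimension $k$ on which
\[
Q[u]=\int_\Omega\left(|\nabla u|^2-(\rho_d^2+s^2)|u|^2\right)
\]
is negative definite. The elements of $E$ are supported in $\omega\times U'$ for some relatively compact open set $U'\subset U$. On $L^2(\Hy^m)$ define
\[
Y=\nu\mathbf 1_{U'},\qquad R=(s^2-L)_+,\qquad K=YRY .
\]
The operator $K$ is nonnegative, and it is trace class by \eqref{eq:plancherel}.

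For $u\in E$ expand $\nu^{n/2}u=\sum_i\psi_i(x)u_i(z)$, and put $f_i=u_i/\nu$, so that $u_i=Yf_i$. The volume element of \eqref{eq:warped} is $\nu^n$ times the product measure. Integration by parts and \eqref{eq:potential} give
\[
Q[u]\ge\sum_i\left(\langle(L-s^2)u_i,u_i\rangle+\tau_i^2\|f_i\|^2\right)
\ge\sum_i\langle(\tau_i^2-K)f_i,f_i\rangle .
\]
Hence $k$ is at most the number of pairs $(i,j)$ with $\tau_i^2<\delta_j(K)$. Counting first in $i$ by \eqref{eq:base}, we get
\[
k\le C_n\Vol(\omega)\Tr K^{n/2}.
\]
Since $n\ge2$, we may apply \eqref{eq:ALT} with $r=n/2$. Together with \eqref{eq:plancherel} and \eqref{eq:density}, this gives
\[
k\le C_n\Vol(\omega)\int_U\nu^n\ \cdot\int_0^s(s^2-t^2)^{n/2}\,mC_mt^{m-1}\dd t=C_d\Vol(\Omega)s^d .
\]
The last equality is Fubini's theorem for the ball of radius $s$ in $\R^n\times\R^m$. We have now bounded the number of eigenvalues strictly below $\rho_d^2+s^2$. The bound is continuous in $s$, so \eqref{eq:laptev} follows.
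\end{proof}

\begin{remark}
Take $n=2$ and $m=1$ in case (a). By Theorem~\ref{thm:convex}, Conjecture~\ref{conj} holds for every right prism in $\Hy^3$ that stands over a convex base of finite area in a totally geodesic plane and is cut off by two equidistant surfaces. In case (b), the theorem of Tang and Wang \cite{TW} gives the conjecture for $\omega\times(a,a')$ in the upper half-space, where $\omega\subset\R^2$ is any bounded simply connected domain and $0<a<a'\le\infty$.
\end{remark}

\end{document}
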